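\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathcal T}
\newcommand{\from}{\colon}

\title{The Embedding Problem for 3-Manifold Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ and $N$ be compact orientable $3$-manifolds. We give an algorithm that decides whether $\pi_1(N)$ is isomorphic to a subgroup of $\pi_1(M)$. As a corollary, one can decide whether $M$ contains an immersed $\pi_1$-injective closed surface of a given genus. The subgroups in question can form infinitely many conjugacy classes, because their pieces can be spun around tori. We control these families by a combination theorem and by linear arithmetic.
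\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Main Results}
The \emph{embedding problem} for a class of finitely presented groups asks for an algorithm that takes presentations of two groups $H$ and $G$ in the class and decides whether $H$ is isomorphic to a subgroup of $G$. No homomorphism is supplied. In this paper a \emph{$3$-manifold group} is the fundamental group of a compact, connected, orientable $3$-manifold. The manifold may be reducible and may have any boundary. Our main result is the following.

\begin{theorem}\label{main}
The embedding problem for $3$-manifold groups is decidable.
\end{theorem}

Taking $H$ to be a surface group, we obtain an algorithm for finding out which essential immersed surfaces exist.

\begin{corollary}\label{cor:surface}
Given a compact orientable $3$-manifold $M$ and a closed surface $S$, one can decide whether there is a $\pi_1$-injective map $S\to M$. In particular, if $M$ is hyperbolic of finite volume, one can compute the least $g\geq2$ for which $\pi_1(M)$ contains a surface group of genus $g$.
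\end{corollary}

At the other extreme, the subgroup has finite index.

\begin{corollary}\label{cor:cover}
Given closed orientable aspherical $3$-manifolds $N$ and $M$, one can decide whether $N$ covers $M$.
\end{corollary}

\subsection*{Related Results}
The word problem for $3$-manifold groups is solved by residual finiteness. The conjugacy problem was solved by Pr\'eaux~\cite{Pre06} and the membership problem by Friedl--Wilton~\cite{FW16}. The solution of the isomorphism problem for closed manifolds goes back to Sela~\cite{Sel95}. See \cite{AFW15b} for a survey.

Two results come closest to Theorem~\ref{main}. Liu~\cite[\S9]{Liu17} showed how to decide whether a \emph{given} map from a closed surface to a closed $3$-manifold is $\pi_1$-injective. For toral relatively hyperbolic groups $H$ and $G$, Dahmani--Groves~\cite{DGr08} compute a finite list of homomorphisms containing every embedding up to conjugacy, provided that $H$ has no essential abelian splitting. This excludes surface groups as sources and graph manifold groups as targets. We know of no earlier algorithm for Corollary~\ref{cor:surface}, even when $M$ is a cusped hyperbolic manifold.

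A hyperbolic $3$-manifold group has finitely many conjugacy classes of subgroups that are isomorphic to a given one-ended group and have no accidental parabolics. This is due to Thurston~\cite[\S8.8]{Thu79} for surface groups, and to Delzant~\cite{Del95} and Dahmani~\cite{Dah06} in much greater generality. Accidental parabolics destroy this finiteness, since they allow spinning around a cusp~\cite{Thu79,BC08}. Han--Rao--Wan~\cite{HRW26} proved that every cusped hyperbolic $3$-manifold has infinitely many conjugacy classes of closed surface subgroups of some fixed genus. So the embedding problem cannot be solved by listing all the subgroups in question.

\subsection*{Proof Outline}
Suppose that both groups are one-ended. An embedding of $H$ in $\pi_1(M)$ pulls the torus decomposition of $M$ back to a splitting of $H$. Using Johannson's work, we compute a finite list containing all such splittings. It remains to embed each vertex group in a piece of $M$ so that the maps on the edge groups match. These maps are integer matrices. We show that the matrices that occur at one vertex form a semilinear set, so that matching is a question in linear arithmetic.

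For a Seifert piece we compute this set directly. For a hyperbolic piece we cut the vertex group along parabolic subgroups into \emph{bricks}. An effective, relative form of the argument of Delzant and Dahmani leaves finitely many possibilities for each brick. What remains is the freedom to spin the bricks around the cusps. Where there is little room to spin, we try all positions. Where there is much room, a combination theorem in the tradition of \cite{Mas88,BC08,MP09} supplies a good position. As in \cite[\S5]{HRW26}, the limit sets lie in parallel strips, which are pushed apart by parabolic translations. We do not compute how much room is enough. Instead we compute a decreasing sequence of semilinear sets that eventually equals the set we want, and this suffices. Free products are then handled by ping-pong.

\subsection*{Future Work.}
Our algorithm runs two searches in parallel, and we obtain no bound on its running time. We also do not treat non-orientable manifolds.

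\begin{question}
Can the embedding problem for $3$-manifold groups be solved in elementary time? Is it decidable when non-orientable manifolds are allowed?
\end{question}

\subsection*{Organization.}
Section~\ref{sec:reduction} reduces the one-ended case to the pieces of the torus decomposition. Sections~\ref{sec:hyp} and~\ref{sec:seifert} treat hyperbolic and Seifert pieces. Section~\ref{sec:main} proves Theorem~\ref{main} and its corollaries.

\section{Reduction to the Pieces}\label{sec:reduction}

In this section, we turn the embedding problem for one-ended groups into a matching problem. We use freely the standard algorithms that test irreducibility and incompressibility, construct torus decompositions and characteristic submanifolds with their fibrations, recognize the geometries, and decide whether two Haken manifolds are homeomorphic~\cite{JT95,Mat07,Kup19}.

Until Section~\ref{sec:main}, $N$ and $M$ are compact, orientable and irreducible, with incompressible or empty boundary. The groups $H=\pi_1(N)$ and $G=\pi_1(M)$ are infinite, hence torsion-free and one-ended. We assume that $H\not\cong\Z^2$ and that $G$ is not virtually solvable.

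\subsection{Full Embeddings}
Cut $M$ along a minimal family of incompressible tori into atoroidal and Seifert fibered \emph{pieces}. A Seifert piece either has a hyperbolic base orbifold or is the twisted $I$-bundle over the Klein bottle. Every other piece is \emph{hyperbolic}: we give its interior a geometrically finite hyperbolic metric whose only cusps come from its boundary tori. It may also have boundary of higher genus.

Let $\TT$ be the Bass--Serre tree. Then
\begin{equation}\label{acyl}
\text{no nontrivial element of $G$ fixes a path of five edges in $\TT$}
\end{equation}
(compare \cite[Lemma 2.4]{WZ10}). Indeed, no interior vertex of such a path is hyperbolic, and at those with hyperbolic base the element is a power of the fiber. Two Klein bottle pieces are never adjacent. So some two fibrations would match across a torus, contradicting minimality.

Let $X$ be a piece, let $\Gamma=\pi_1(X)$, and let $P_1,\dots,P_m\cong\Z^2$ be the groups of its boundary tori. A \emph{cusp} is a coset $gP_j$. It is \emph{interior} if the $j$th torus lies in the interior of $M$. When $X$ or its base is hyperbolic, we identify cusps with parabolic fixed points.

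\begin{defi}
A \emph{marked group} is a finitely presented group $K$ with a finite, possibly empty, list of subgroups $A_1,\dots,A_r$, each isomorphic to $\Z$ or $\Z^2$. These are its \emph{marks}. An automorphism is \emph{marked} if it agrees on each mark with some conjugation.
\end{defi}

\begin{defi}
A \emph{full embedding} of $K$ in $X$ is an injective homomorphism $\phi\from K\to\Gamma$ together with cusps $g_iP_{j(i)}$, $1\leq i\leq r$, that lie in distinct $\phi(K)$-orbits and satisfy
\[
\phi^{-1}\bigl(g_iP_{j(i)}g_i^{-1}\bigr)=A_i .
\]
Its \emph{datum} is the list of indices $j(i)$ and of injective maps
\[
\psi_i\from A_i\to P_{j(i)},\qquad \psi_i(a)=g_i^{-1}\phi(a)g_i .
\]
If $X\neq M$, the embedding is \emph{filling} when every interior cusp is in the $\phi(K)$-orbit of some $g_iP_{j(i)}$. If $X=M$ is hyperbolic, it is filling when $\phi(K)$ and $\Gamma$ have the same limit set. If $X=M$ is Seifert, every full embedding is called filling.

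We write $D(K,X)$ for the set of data of full embeddings, and $D'(K,X)$ for the set of data of non-filling ones.
\end{defi}

Precomposing with a marked automorphism changes neither the datum nor the property of being filling.

A subset of $\Z^n$ is \emph{semilinear} if it is definable in Presburger arithmetic. From a defining formula one can write it as a finite union of sets $a+\mathbb Nb_1+\dots+\mathbb Nb_k$~\cite{GS66}. A polynomial vanishes on such a set exactly when substituting the parametrization gives the zero polynomial. This proves the following.

\begin{lemma}\label{lem:presburger}
One can decide whether a given semilinear set contains a point at which a given integer polynomial is nonzero.
\end{lemma}

We call a set of data \emph{semilinear} if, for each choice of the $j(i)$, it consists of the tuples of injective maps in a semilinear subset of $\prod_i\operatorname{Hom}(A_i,P_{j(i)})$. Injectivity is the nonvanishing of the polynomial $\prod_i\det(\psi_i^{\mathsf T}\psi_i)$.

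Let $\mathcal H$ be a splitting of $H$ with edge groups $\Z$ or $\Z^2$. Mark each vertex group by the incident edge groups. An embedding $H\to G$ \emph{realizes} $\mathcal H$ if there is an equivariant injective simplicial map from the tree of $\mathcal H$ to $\TT$. Data at the vertices \emph{match} if the two ends of each edge are sent to boundary tori that are glued in $M$, and the two maps $\psi_i$ correspond under the gluing. For fixed indices this is a linear condition.

\begin{lemma}\label{lem:glue}
Some embedding realizes $\mathcal H$ if and only if the vertex groups have full embeddings in pieces with matching data. If $\TT$ is not a point, the map of trees is onto if and only if all these full embeddings are filling.
\end{lemma}

\begin{proof}
An embedding that realizes $\mathcal H$ restricts to matching full embeddings of the vertex groups. Conversely, matching full embeddings define a morphism of graphs of groups, hence a homomorphism and an equivariant map of trees~\cite[\S2]{Bas93}. The conditions on cusps say that this map is locally injective, so it is injective. The kernel therefore lies in a vertex group and is trivial. The map is onto exactly when it is locally onto, which is the filling condition.
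\end{proof}

\subsection{Listing the Splittings}
Let $N'$ be a compact orientable irreducible manifold with $\pi_1(N')\cong H$. A \emph{system} in $N'$ is a possibly empty union $F$ of disjoint essential annuli and tori, no five of which are parallel. It defines a splitting of $H$. Since $H$ is one-ended and no component of $F$ is boundary parallel, each vertex group $K=\pi_1(Q)$ has two properties:
\begin{enumerate}
\item[(V1)] $K$ does not split freely relative to its marks;
\item[(V2)] if $K$ has exactly one mark, then that mark is not $K$.
\end{enumerate}
We call the vertex \emph{pared} if $K$ is non-abelian and $Q$, with its marked annuli and all its boundary tori, is a pared manifold. This means that the corresponding subgroups form a malnormal family and contain every $\Z^2$ up to conjugacy. It can be checked from the characteristic submanifold. By hyperbolization, $K$ is then hyperbolic relative to these subgroups.

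A \emph{Dehn flip} removes a solid torus whose frontier consists of essential annuli and glues in a solid torus, in such a way that the identity of the complement extends to a homotopy equivalence of the solid tori. We recall the following theorem.

\begin{theorem}[{\cite[\S29]{Joh79}}]\label{thm:flips}
If $\partial N\neq\varnothing$, there are finitely many manifolds $N'$ as above up to homeomorphism, and each is obtained from $N$ by finitely many Dehn flips.
\end{theorem}

\begin{theorem}\label{thm:list}
One can compute finitely many pairs $(N',F)$ with the following property. Every embedding $H\to G$ realizes the splitting given by one of them, for some identification $\pi_1(N')\cong H$, and does so with only pared vertices sent to hyperbolic pieces.
\end{theorem}

\begin{proof}
Suppose first that $N$ is Seifert fibered. Then $H$ has an infinite cyclic normal subgroup and is not virtually cyclic, so by \eqref{acyl} every copy of $H$ in $G$ fixes a vertex. That vertex is not hyperbolic, because $H\not\cong\Z^2$. The pair $(N,\varnothing)$ suffices. From now on $N$ is not Seifert fibered, so no $N'$ is.

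Let $H\leq G$. Take the minimal $H$-invariant subtree of $\TT$, or a fixed vertex if there is one. The quotient graph is finite. The edge groups are $\Z$ or $\Z^2$, since $H$ is one-ended, and so the vertex groups are finitely generated. In the cover of $M$ with group $H$, each vertex of the quotient gives a cover of a piece, and each edge gives a torus or an open annulus.

Choose a compact core in each of these annuli. By the relative core theorem~\cite{McC86}, each of the covers of pieces has an irreducible compact core that meets its boundary exactly in the chosen annuli and in all the torus components. The union of these cores is an irreducible manifold $N'$ with group $H$. The surfaces along which they meet are essential, by minimality of the subtree, and no five are parallel, by \eqref{acyl}. So they form a system whose splitting is realized.

A vertex group in a hyperbolic piece is non-abelian. Otherwise it would have at most one mark, and would equal that mark if there were one, contradicting (V2) or $H\not\cong\Z^2$. Its marks and boundary tori give the full stabilizers of inequivalent cusps, including all those of rank two. So the vertex is pared.

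Next we list the systems in a given $N'$ up to homeomorphism. If $N'$ is not Haken, only the empty system exists. Otherwise compute the characteristic submanifold $V$. Any system can be isotoped into $V$ and made vertical or horizontal in each component~\cite[\S\S5, 10]{Joh79}. A horizontal surface would meet the frontier of its component. The frontier is empty only when $N'$ is an $I$-bundle over a closed hyperbolic surface, and this has no horizontal annulus or torus. So the system is vertical.

It therefore lies over a family of essential arcs and curves in the bases, no five of them parallel. There are finitely many such families up to isotopy and homeomorphisms that are the identity near the boundary and the cone points. They can be listed by the topological types of their complements. These homeomorphisms lift to $V$ and extend to $N'$ by the identity.

Finally we list the manifolds $N'$. If $N$ is closed, then $N'\cong N$~\cite[\S2.1]{AFW15a}. Otherwise, the frontier of the solid torus in a Dehn flip is a system, as no three of its components are parallel. The new solid torus has the same number of annuli with the same winding number, and there are finitely many ways to choose and attach it. So we can list the results of one flip. We repeat until no new homeomorphism type appears. By Theorem~\ref{thm:flips} this process stops and finds every $N'$.
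\end{proof}

\section{The Hyperbolic Pieces}\label{sec:hyp}

In this section, $X$ is a hyperbolic piece with group $\Gamma$, and $K$ is the group of a pared vertex. Our goal is to approximate $D(K,X)$ and $D'(K,X)$ by semilinear sets. We add the unmarked boundary tori of the vertex to the marks of $K$, but ignore them in the datum and in the definition of filling. This imposes no new condition on a full embedding, since every $\Z^2$ in $\Gamma$ is parabolic.

Write $\Lambda(S)$ for the limit set of $S\leq\Gamma$. Every $\Gamma$-orbit of cusps is dense in $\Lambda(\Gamma)$, so a full embedding with $\Lambda(\phi(K))\neq\Lambda(\Gamma)$ is non-filling.

\subsection{Computing with Subgroups}
A finitely generated subgroup of $\Gamma$ is either geometrically finite, or contains with index at most two the fiber group of a fibered finite cover of $X$~\cite{Ago04,CG06,Can96}. In the second case it meets the stabilizer of every cusp nontrivially. In the first case it is a retract of a finite-index subgroup of $\Gamma$~\cite{Ago13,Wis21,CDW12}. (If $X$ has boundary of higher genus, cap it off with acylindrical hyperbolic manifolds to reduce this statement to finite volume.) We use this dichotomy as in \cite{FW16}.

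\begin{lemma}\label{lem:subgroups}
Given generators of $S\leq\Gamma$, one can compute a presentation of $S$, decide whether $S$ is geometrically finite, and decide whether $\Lambda(S)=\Lambda(\Gamma)$. The cusps with nontrivial stabilizer in $S$ form finitely many $S$-orbits, and one can compute representatives and their stabilizers.
\end{lemma}

\begin{proof}
Search in parallel for a fibration as above and for a retraction $r\from\Gamma_0\to S$, where $\Gamma_0$ has finite index in $\Gamma$. If a fibration is found, everything can be read from it.

A retraction gives a presentation of $S$. In this case $\Lambda(S)=\Lambda(\Gamma)$ exactly when $S$ has finite index, that is, when $r$ is the identity. Write $P_\xi$ for the stabilizer in $\Gamma_0$ of a cusp $\xi$, and suppose that $S\cap P_\xi\neq1$. The abelian group $r(P_\xi)$ contains $S\cap P_\xi$, so it fixes $\xi$. Hence $S\cap P_\xi=r(P_\xi)$.

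If $\xi=g\eta$ with $g\in\Gamma_0$, then $r(P_\eta)$ is a nontrivial parabolic group fixing $r(g)^{-1}\xi$. So we meet every relevant $S$-orbit by letting $\eta$ run over representatives of the $\Gamma_0$-orbits and taking the fixed points of those $r(P_\eta)$ that are nontrivial and parabolic. Being parabolic is decidable~\cite{Dah09}. The same formula shows that two relevant cusps in one $\Gamma_0$-orbit are in one $S$-orbit.
\end{proof}

Given a homomorphism to $\Gamma$ from a marked group with solvable word problem, we can thus decide whether it is a full embedding. For injectivity, test the relators of the image in the source. We can also decide whether it is filling, because when the limit sets agree every cusp has nontrivial stabilizer.

\subsection{Bricks and Joints}
Call a marked group \emph{pared} if it is torsion-free, non-abelian, hyperbolic relative to its marks, and satisfies (V1). Given the first three conditions, (V1) is decidable~\cite[\S3]{DT19}. We recall the canonical JSJ splitting, with terminal vertices added for the marks where necessary.

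\begin{theorem}[{\cite[\S9]{GL17}, \cite[\S3]{DT19}, \cite[\S\S4--5]{DGr08}}]\label{thm:jsj}
A pared group has a computable splitting, preserved by isomorphisms that respect the conjugacy classes of the marks, in which every edge joins an \emph{abelian} vertex to a non-abelian \emph{rigid} or \emph{surface} vertex. It has the following properties.
\begin{enumerate}
\item The stabilizers of the abelian vertices of the tree are distinct maximal abelian subgroups, and they include the marks.
\item A surface vertex group is the group of a compact hyperbolic surface whose boundary components correspond to the incident edges.
\item Rigid vertex groups and edge groups are elliptic in every splitting over abelian subgroups relative to the marks.
\item The isomorphisms between two rigid vertex groups that respect the incident edge groups form finitely many conjugacy classes, and these can be listed.
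\end{enumerate}
\end{theorem}

\begin{defi}
A \emph{brick decomposition} of $K$ is obtained from the canonical splitting in two steps. First cut the surfaces along some disjoint simple closed geodesics in their interiors, each of which becomes an abelian vertex. Then choose some of the original abelian vertices that are not marks, and collapse all edges at them. The remaining abelian vertices are the \emph{joints}, and the other vertices are the \emph{bricks}.
\end{defi}

Up to marked automorphisms of $K$ there are finitely many brick decompositions, and we can list them. Property (1) holds for the joints. A brick $B$, marked by its incident edge groups, is again pared, being a vertex group of a peripheral splitting~\cite{Bow01}.

Call a full embedding $\phi$ of $B$ \emph{indecomposable} if $B$ has a fixed point whenever it acts on a tree so that the marks are elliptic and every edge stabilizer has trivial or parabolic image under $\phi$.

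\begin{lemma}\label{lem:bricks}
For every full embedding $\phi$ of $K$, there is a brick decomposition such that $\phi$ restricts to an indecomposable full embedding of each brick.
\end{lemma}

\begin{proof}
Cut along a maximal family of disjoint simple closed geodesics with parabolic image, and collapse at the abelian vertices with loxodromic image. Then the joints are parabolic, and by (1) the restriction to each brick $B$ is full.

Let $B$ act on a tree as in the definition. This action refines the brick decomposition of $K$. By (3), the rigid vertex groups and the edge groups inside $B$ are elliptic, and hence so are the cyclic vertex groups. If one of the subsurface groups were not elliptic, it would contain a non-peripheral simple closed curve fixing an edge~\cite[\S5]{GL17}. That curve would have parabolic image, contradicting maximality. So all the vertex groups merged into $B$ are elliptic. None of them has parabolic image, so each fixes a unique vertex. Adjacent ones share an element with loxodromic image, so they fix the same vertex. Hence $B$ fixes it.
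\end{proof}

To list the indecomposable embeddings we recall Dahmani's version of the canonical representatives of Rips--Sela~\cite{RS95}. Present $\Gamma$ as the quotient of a free product
\[
\tilde\Gamma=F_0*P_1*\dots*P_m
\]
by finitely many \emph{relators}, where $F_0$ is free of finite rank. Measure length in $\tilde\Gamma$ and $\Gamma$ using a basis of $F_0$ and all elements of the $P_j$. One can compute a constant $c_0$ such that a word of length $\ell$ that is trivial in $\Gamma$ is a product of at most $c_0\ell$ conjugates of relators and their inverses~\cite{Dah08}.

\begin{theorem}[\cite{Dah06,Dah09}]\label{thm:canonical}
Given $t$, one can compute $\kappa$ with the following property. For any $t$ triples in $\Gamma$, each with product $g_1g_2g_3=1$, the elements involved have lifts $\tilde g\in\tilde\Gamma$, compatible with inversion, such that $|\tilde g|\leq\kappa(|g|+1)$ and each product $\tilde g_1\tilde g_2\tilde g_3$ is conjugate in $\tilde\Gamma$ to a word of length at most $\kappa$.
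\end{theorem}

\begin{lemma}\label{lem:finite}
For each brick $B$, one can compute a finite list of full embeddings that contains every indecomposable one, up to conjugacy and marked automorphisms of $B$.
\end{lemma}

\begin{proof}
We first list the possible images. Build a complex with group $\tilde\Gamma$ from a rose and $m$ tori, each joined to the base vertex by an edge. Attach one cell for each relator, obtaining a finite complex $Y$ with group $\Gamma$. Let $\Delta$ be a finite complex of triangles with group $B$, in which each mark is generated by loop edges at a vertex of its own.

An indecomposable full embedding $\phi$ is described by labelling the edges of $\Delta$ with elements of $\Gamma$, so that the loops of each mark are labelled in a single $P_j$. Lift the labels by Theorem~\ref{thm:canonical}. Then replace the lift on each loop of a mark by the single letter of $P_j$ that it represents. The boundary word of each triangle is now a product of at most four conjugates of words that are trivial in $\Gamma$ and have length at most $2\kappa+1$. So $\phi$ is induced by a map $f\from\Delta\to Y$ that sends the loops of each mark into a torus and passes over relator cells at most $c$ times, where $c$ is computable from $\Delta$ and $\Gamma$.

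Lift $f$ to the cover $\hat Y$ with group $\phi(B)$. Delete from $\hat Y$ the open relator cells that the lift misses, and call the result $W$. Let $W_1$ be the union of all vertices and the remaining closed relator cells, and let $W_2$ be the preimage of the tori. In the universal cover of $W$ form a graph as follows. Its vertices are the components of the preimages of $W_1$ and of $W_2$. Its edges are the components of the preimage of $W_1\cap W_2$, together with the $1$-cells lying over neither $W_1$ nor $W_2$. This graph is a tree, because the universal cover is simply connected.

The group $B$ acts on this tree through the lift of $f$. The marks are elliptic and the edge stabilizers have trivial or parabolic image. So $B$ fixes a vertex, which is of type $W_1$ because $B$ is non-abelian. Hence the fundamental group of some component of $W_1$ maps onto $\pi_1(\hat Y)=\phi(B)$. That component is a union of at most $c$ closed relator cells. Therefore a conjugate of $\phi(B)$ is generated by edge loops in $Y$ of computably bounded length. This gives a finite list of subgroups $S$.

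It remains to list the isomorphisms $B\to S$. By Lemma~\ref{lem:subgroups} there are finitely many ways to assign distinct orbits of cusps to the marks of $B$. Mark $S$ by their stabilizers. Discard the choice unless $S$ is non-abelian, all its rank-two cusps are used, and (V1) holds. Then $S$ is pared, and we compute the canonical splittings of $B$ and $S$.

A rank-two mark of $B$ lies in a rigid vertex group of $K$ contained in $B$. By (3), it therefore lies in a rigid vertex group of $B$. So every abelian vertex group of $B$ contains an incident edge group with finite index, and an isomorphism is determined on it by its restriction to that edge group. Now run through the isomorphisms of the underlying graphs, the isomorphisms of rigid vertex groups given by (4), and the finitely many maps on boundary groups induced by homeomorphisms of the surfaces. For each choice, check whether it extends over the abelian vertices, and if so record one resulting isomorphism. Two isomorphisms arising from the same choice differ by a marked automorphism of $B$.
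\end{proof}

\subsection{Spinning the Bricks}
A \emph{pattern} is a listed brick decomposition together with a listed full embedding $\phi_B$ of each brick. Each edge $e$, with group $E_e$, then comes with an element $g_e\in\Gamma$ and a map
\[
\psi_e=g_e^{-1}\phi_B(\cdot)g_e\from E_e\to P_j .
\]
We require all edges at a joint $A$ to give the same group $P_j$, which we denote by $P_A$. There are finitely many patterns.

It is convenient to have the edge groups closed under taking roots in the joints. So we replace $E_e$ by its root closure $\hat E_e$ in $A$, and $B$ by $B*_{E_e}\hat E_e$. This does not change the joint vertices of the tree or their stabilizers. The map $\psi_e$ has at most one extension to $\hat E_e$. If there is none, we discard the pattern. Otherwise we use it to extend $\phi_B$. We keep the old notation.

A \emph{joint map} $\psi$ is a family of injective homomorphisms $\psi_A\from A\to P_A$ that extend the $\psi_e$. It determines a datum, since the marks are joints. A \emph{spin} $s$ is a choice of $s_e\in P_A$ for each edge $e$ at each joint $A$. Together they define a homomorphism
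\[
\phi_{\psi,s}\from K\to\Gamma
\]
as follows. In a loop in the graph of groups, apply $\phi_B$ or $\psi_A$ to each vertex group element, and replace each edge $e$, oriented from brick to joint, by $g_es_e$. The same rule sends a path ending at a joint $A$ to some $g\in\Gamma$, and hence to a cusp $gP_A$. This defines an equivariant map $\xi$ from the joint vertices of the tree to the cusps.

Marked automorphisms of bricks extend to marked automorphisms of $K$, and the centralizer of $\psi_e(E_e)$ in $\Gamma$ is $P_A$. So by Lemmas~\ref{lem:bricks} and~\ref{lem:finite},
\begin{equation}\label{allpatterns}
\begin{gathered}
\text{every full embedding of $K$ is some $\phi_{\psi,s}$ for some pattern,}\\
\text{up to conjugacy and marked automorphisms.}
\end{gathered}
\end{equation}

Fix a pattern. Call a joint \emph{spinnable} if its incident edge groups are all the same cyclic group and its valence in the tree is at least two. Any other joint is either cyclic of valence one, or has rank two and contains the group generated by its edge groups with finite index. In both cases the pattern determines $\psi_A$.

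\begin{defi}
Let $\psi$ be a joint map and $n\geq1$. A joint $A$ is \emph{$n$-loose} if it is spinnable and $[P_A:\psi_A(A)]>n$, where the index may be infinite. Deleting the $n$-loose joints leaves subgraphs of groups called \emph{clusters}. We mark each cluster by its joints and by the edges that lead to $n$-loose joints.

We say that $\psi$ is \emph{$n$-admissible} if there is a spin $s$ such that $\phi_{\psi,s}$ restricts to a full embedding of every cluster, and such that these restrictions have geometrically finite images if some joint is $n$-loose.
\end{defi}

\begin{lemma}\label{lem:admissible}
The $n$-admissible joint maps form a semilinear set that can be computed from $n$. If $\phi_{\psi,s}$ is injective, then $\psi$ is $n$-admissible for every $n$.
\end{lemma}

\begin{proof}
Fix the set of $n$-loose joints. At every other joint there are finitely many possible images $\psi_A(A)$. Two choices of $\psi_A$ with the same image differ by an automorphism of $A$ that fixes the edge groups, and this extends to the graph of groups. Multiplying $s_e$ by an element of $\psi_A(A)$ amounts to a Dehn twist. The spin at a joint of valence one has no effect, and spins at $n$-loose joints only conjugate the clusters. So, up to conjugacy and automorphisms preserving the conjugacy classes of the marks, there are finitely many restrictions to the clusters. We test each by Lemma~\ref{lem:subgroups}.

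Thus admissibility depends, in a computable way, only on the set of $n$-loose joints and on the images at the other joints. The map $\psi_A$ can vary only at a spinnable joint $A=\langle a,b\rangle\cong\Z^2$ with edge group $\langle a\rangle$. There $\psi_A(a)$ is fixed, so the index $|\det(\psi_A(a),\psi_A(b))|$ is the absolute value of a linear function. Hence the conditions are semilinear.

Now suppose that $\phi_{\psi,s}$ is injective. For a joint vertex $v$, the stabilizer of $\xi(v)$ in $K$ is abelian, so by Theorem~\ref{thm:jsj}(1) it equals the stabilizer of $v$. It follows that $\xi$ is injective and that the restrictions to the clusters are full. If some joint is $n$-loose, then the subtree of any cluster is separated from some joint vertex $v$ by an $n$-loose joint vertex. An element of the cluster group that fixes $v$ fixes both joint vertices, so it is trivial. Thus $\xi(v)$ has trivial stabilizer in the cluster, whose image is therefore geometrically finite.
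\end{proof}

For the converse we need an estimate on horoballs. Choose a $\Gamma$-invariant family of disjoint horoballs at the cusps. For a cusp $\zeta$, use upper half-space coordinates in which $\zeta=\infty$ and its horoball begins at height $1$. Let $d_\zeta$ be the resulting Euclidean metric on $\partial\mathbb H^3\setminus\{\zeta\}=\C$. The induction below is the one familiar from Behrstock's inequality for subsurface projections.

\begin{lemma}\label{lem:chain}
Let $\zeta_0,\dots,\zeta_k$ be cusps, with $k\geq1$ and consecutive ones distinct. Suppose that $d_{\zeta_i}(\zeta_{i-1},\zeta_{i+1})\geq2$ for $0<i<k$. Then $\zeta_k\neq\zeta_0$ and $d_{\zeta_0}(\zeta_1,\zeta_k)\leq1$.
\end{lemma}

\begin{proof}
The case $k=1$ is trivial. For $k>1$, induction gives $\zeta_k\neq\zeta_1$ and $d_{\zeta_1}(\zeta_2,\zeta_k)\leq1$. So $d_{\zeta_1}(\zeta_0,\zeta_k)\geq1$, and in particular $\zeta_k\neq\zeta_0$. Put $\zeta_1=\infty$ and $\zeta_0=0$, so that $|\zeta_k|\geq1$. The horoball at $0$ has diameter $\lambda\leq1$, and the map $z\mapsto\lambda/z$ gives normalized coordinates at $\zeta_0$. Hence $d_{\zeta_0}(\zeta_1,\zeta_k)=\lambda/|\zeta_k|\leq1$.
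\end{proof}

\begin{lemma}\label{lem:spin}
For every $n$ there is $n'>n$ with the following property. Suppose that $\psi$ is $n$-admissible, that some joint is $n$-loose, and that every $n$-loose joint is $n'$-loose. Then $\phi_{\psi,s}$ is a non-filling full embedding for some spin $s$.
\end{lemma}

\begin{proof}
In this proof ``loose'' means $n$-loose. At the other joints choose spins that witness admissibility. As in the proof of Lemma~\ref{lem:admissible}, the images of the clusters, with their marked cusps, belong to a finite set up to conjugacy, and this set depends only on $n$.

Let $A$ be a loose joint with edge group $E$, and use normalized coordinates at the cusp $P_A$. The group $\psi_A(E)$ is generated by a translation $\tau$ that depends only on the pattern. For an edge $e$ at $A$, let $\Lambda_e\subset\C$ be the limit set, with $\infty$ removed, of the adjacent cluster when $s_e=1$. The cluster is geometrically finite and its stabilizer of $\infty$ is $\langle\tau\rangle$. So $\Lambda_e/\langle\tau\rangle$ is compact, and $\Lambda_e$ lies in a strip $\Sigma_e$ parallel to $\tau$. The width of $\Sigma_e$ is bounded in terms of $n$.

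For general spins, the clusters adjacent to this joint vertex have their limit sets in the strips
\[
\psi_A(x)s_e^{-1}\Sigma_e,\qquad e\text{ an edge at }A,\quad x\in A/E.
\]
Choose $\rho$ so that every disk of radius $\rho$ meets every $P_A$-orbit in $\C$. We choose the $s_e$ so that these strips are pairwise more than $2+2\rho$ apart. If $A=E$, this is possible because there are finitely many strips. If $A\cong\Z^2$, the strips repeat with transverse period
\[
[P_A:\psi_A(A)]\cdot\operatorname{area}(\C/P_A)/|\tau| ,
\]
so it is possible once $n'$ is large. The choices at different loose joints are independent.

Let $v\neq v'$ be joint vertices of the tree. List $v$, then the loose joint vertices strictly between $v$ and $v'$, then $v'$. Let $\zeta_0,\dots,\zeta_k$ be their images under $\xi$. Consecutive vertices in the list lie in or next to a common cluster, so their images are distinct by fullness. For $0<i<k$, the cusps $\zeta_{i-1}$ and $\zeta_{i+1}$ lie in different strips at $\zeta_i$. Lemma~\ref{lem:chain} gives $\xi(v)\neq\xi(v')$.

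So $\xi$ is injective. Therefore the stabilizer of $\xi(v)$ in $K$ is the stabilizer of $v$, and distinct joints give distinct orbits of cusps. The kernel of $\phi_{\psi,s}$ lies in a joint group, on which $\phi_{\psi,s}$ is injective. Thus $\phi_{\psi,s}$ is a full embedding.

Finally let $v$ be loose. By Lemma~\ref{lem:chain}, every other cusp $\xi(v')$ is within distance $1$ of a strip at $\xi(v)$. The limit set of $\phi_{\psi,s}(K)$ lies in the closure of these cusps. It therefore misses a strip of width $2\rho$, and such a strip contains a cusp of $\Gamma$. So the embedding is non-filling.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:hyp}
Let $D$ be $D(K,X)$ or $D'(K,X)$. Then $D$ is recursively enumerable, and one can compute semilinear sets $D_1\supseteq D_2\supseteq\cdots$ such that $D_n=D$ for all sufficiently large $n$. Both algorithms are uniform in $K$ and $X$.
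\end{theorem}

\begin{proof}
To enumerate $D$, enumerate the homomorphisms $K\to\Gamma$ and test them by Lemma~\ref{lem:subgroups}.

Suppose that $D=D(K,X)$. Let $D_n$ consist of the data of those joint maps, over all patterns, that are $l$-admissible for every $l\leq n$. By Lemma~\ref{lem:admissible} and \eqref{allpatterns}, this is a computable semilinear set containing $D$.

Fix a pattern with $J$ joints. Put $n_0=1$ and $n_{k+1}=n_k'$, using Lemma~\ref{lem:spin}. Let $\psi$ be $l$-admissible for all $l\leq n_J$. One of the $J+1$ intervals $(n_k,n_{k+1}]$, $0\leq k\leq J$, contains none of the indices $[P_A:\psi_A(A)]$. If no joint is $n_k$-loose, then $K$ is a single cluster, and admissibility provides a full embedding. Otherwise Lemma~\ref{lem:spin} provides one. In either case the datum of $\psi$ lies in $D$. Since there are finitely many patterns, $D_n=D$ for large $n$.

For $D'(K,X)$, add to the definition of admissibility the requirement that $\phi_{\psi,s}$ be non-filling when no joint is loose. This is checked on the same finite list of homomorphisms. The embeddings from Lemma~\ref{lem:spin} are non-filling, so the same proof applies.
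\end{proof}

\section{The Seifert Pieces}\label{sec:seifert}

In this section, we compute $D(K,X)$ and $D'(K,X)$ for a Seifert piece $X$. We begin with two standard lemmas, which are used again in Section~\ref{sec:main}.

\begin{lemma}\label{lem:lift}
Let $K$ and $\Gamma$ be finitely presented, and let $L\cong\Z^k$ be a normal subgroup of $\Gamma$ with a given basis. The lifts $\phi\from K\to\Gamma$ of a given homomorphism $K\to\Gamma/L$ correspond to the integer solutions of a computable linear system. For each $x\in K$, the value $\phi(x)$ depends affinely on the solution.
\end{lemma}

\begin{proof}
Lift the images of the generators, multiply them by unknown elements of $L$, and substitute in the relators. Conjugation acts linearly on $L$.
\end{proof}

A group of homeomorphisms is \emph{wandering} if some nonempty open set is disjoint from all its translates by nontrivial elements. A group acting on $Y$ is \emph{extremely proximal} if for all nonempty open $U,V\subset Y$ some element maps $Y\setminus U$ into $V$. This holds for a non-elementary Fuchsian or Kleinian group on its limit set. It also holds for a group acting minimally on a tree with no invariant point, line or end, on the space of ends.

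\begin{lemma}\label{lem:pingpong}
Let a group act on an infinite Hausdorff space $Y$, with an extremely proximal subgroup $G_0$ and wandering subgroups $H_1,\dots,H_k$. For some of the indices $i$, let $y_i\in Y$ be fixed by $H_i$. Then each $H_i$, together with $y_i$, can be moved by an element of $G_0$ so that the $H_i$ generate their free product and this product is wandering. Moreover, under this product the $y_i$ lie in distinct orbits and have stabilizers $H_i$.
\end{lemma}

\begin{proof}
Choose disjoint nonempty open sets $V_0,\dots,V_k$. Let $U_i$ be a wandering open set for $H_i$ that misses $y_i$, and move it so that $Y\setminus U_i\subset V_i$. Every nontrivial element of $H_i$ now maps $Y\setminus V_i$ into $V_i$. So a nonempty reduced word maps $V_0$ off itself, which proves the first assertion.

Suppose that a reduced word sends $y_i$ to $y_j$. Delete its last letter if that lies in $H_i$, and its first letter if that lies in $H_j$. A nonempty remainder would send $y_i$ into some $V_l$ with $l\neq j$. So the word lies in $H_jH_i$ and $y_i=y_j$. This gives $i=j$ and the second assertion.
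\end{proof}

\begin{theorem}\label{thm:seifert}
Let $K=\pi_1(Q)$ be a vertex group from Theorem~\ref{thm:list} and let $X$ be a Seifert piece. Then $D(K,X)$ and $D'(K,X)$ are computable semilinear sets.
\end{theorem}

\begin{proof}
Suppose first that $X$ is the twisted $I$-bundle over the Klein bottle, so that $[\Gamma:P_1]=2$. If $K$ has no marks, then $K=H$, and it embeds exactly when it is the Klein bottle group. Such an embedding is non-filling. If $K$ has marks, choose a homomorphism $K\to\Gamma/P_1$ and a cusp for each mark. The conditions on stabilizers and orbits, and the filling condition, depend only on these finitely many choices. They force each mark to have index at most two, so a lift is injective exactly when the $\psi_i$ are. Lemma~\ref{lem:lift} finishes this case.

Now let the base be hyperbolic. Let $h$ be the regular fiber, and regard $\bar\Gamma=\Gamma/\langle h\rangle$ as a lattice in $\operatorname{Isom}(\mathbb H^2)$. It contains no reflections. For a full embedding $\phi$, put
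\[
K_0=\phi^{-1}(\langle h\rangle),\qquad \bar K=K/K_0,\qquad \bar A_i=A_i/K_0 .
\]
Each $\bar A_i$ is trivial or infinite cyclic.

We can list the possibilities for $K_0$. If $K$ is not virtually abelian, then $K_0$ is its maximal cyclic normal subgroup. This is the fiber group if $Q$ is Seifert fibered. Otherwise it is trivial, and $Q$ must be a handlebody or an $I$-bundle over a closed surface. If $K$ is virtually abelian and some $\bar A_i$ is nontrivial, then $A_i=K$ and every other mark equals $K_0$. So by (V2), $K_0$ is one of the marks whenever there are any. If there are none, then $K=\langle a,b\mid bab^{-1}=a^{-1}\rangle$ and $K_0$ is $\langle a\rangle$ or $\langle b^2\rangle$.

Fix a candidate $K_0=\langle k_0\rangle$ that is normal, is contained in every mark, and has quotients $\bar A_i$ of the stated form. A homomorphism $\phi$ is a full embedding with $\phi^{-1}(\langle h\rangle)=K_0$ exactly when two conditions hold. It must embed $K_0$ in $\langle h\rangle$. It must also induce an embedding $\bar\phi\from\bar K\to\bar\Gamma$ under which the $\bar A_i$ are the stabilizers of inequivalent cusps. We separate two cases.

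\smallskip
\emph{Case 1: $\bar\phi(\bar K)$ has finite index.}
The index is $\chi(\bar K)/\chi(\bar\Gamma)$, and all $\bar A_i$ are infinite. List the subgroups of this index, the assignments of distinct orbits of cusps to the marks, and the generators of their stabilizers. These choices determine whether the embedding is filling. For hyperbolic groups with marked subgroups, Dahmani--Guirardel~\cite[Theorem 8.1]{DGu11} decide isomorphism and compute generators of the group of marked automorphisms. So for each choice we can find one map $\bar\phi$ if any exists. The others differ from it by the group $\mathcal A$ of marked automorphisms of $\bar K$.

Let $\mathcal A_0\leq\mathcal A$ consist of the automorphisms induced by marked automorphisms of $K$. We claim that it has finite index. This is clear if $K_0=1$. Otherwise let $w\from\bar K\to\{\pm1\}$ give the action on $K_0$. The automorphisms that preserve $w$ and act on each $\bar A_i$ as conjugation by an element of $\ker w$ have finite index in $\mathcal A$. They act on the relative cohomology group
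\[
H^2(\bar K,\{\bar A_i\};\Z_w),
\]
which classifies extensions equipped with splittings over the $\bar A_i$. Choose such splittings for $K$. An automorphism that fixes the resulting class lies in $\mathcal A_0$. The cohomology group is finitely generated of rank at most one, because $\bar K$ is the group of a compact $2$-orbifold and the $\bar A_i$ are boundary groups. So its automorphism group is finite, and the claim follows.

Membership in $\mathcal A_0$ is decidable by Lemma~\ref{lem:lift}. Indeed, the conjugating element for $A_i$ is determined modulo the abelian group $A_i$, so being marked is a linear condition on a lift. The lift is an automorphism exactly when it sends $k_0$ to $k_0^{\pm1}$. We can therefore compute coset representatives for $\mathcal A_0$. This leaves finitely many maps $\bar\phi$ up to marked automorphisms of $K$. For each of them, the data of the lifts that are injective on $K_0$ form a computable semilinear set, again by Lemma~\ref{lem:lift}.

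\smallskip
\emph{Case 2: $\bar\phi(\bar K)$ has infinite index.}
The quotient orbifold has infinite area. So $\bar K$ is a free product of cyclic groups, and conjugates of the nontrivial $\bar A_i$ occur as distinct factors. By \cite[Theorem 8.1]{DGu11} we can decide whether $\bar K$ has such a decomposition and find one. By (V1) and (V2), $K_0\neq1$. Conjugate the marks so that the $\bar A_i$ are factors, counting the trivial ones as trivial factors. Then $K$ is the amalgam over $K_0$ of the preimages of the factors.

Write $\phi(k_0)=h^d$ with $d\neq0$. The following conditions are necessary.
\begin{enumerate}
\item[(a)] For every mark, $\psi_i(k_0)$ is conjugate in $\Gamma$ to $h^d$. That is, it equals $h^d$, or it equals $h^{-d}$ and $h$ is not central.
\item[(b)] If an infinite cyclic factor inverts $k_0$, then $h$ is not central.
\item[(c)] For every finite factor of order $p>1$, the integer $p$ divides the order of some cone point of the base, and $\gcd(d,p)=1$.
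\end{enumerate}
To see (c), note that the preimage of the factor is generated by a $p$th root of $k_0$. An element of $\Gamma$ with nontrivial torsion image in $\bar\Gamma$ is conjugate to a power of a singular fiber $y$, where $y^q=h$ and $q$ is the order of the cone point. Such a power is a $p$th root of $h^{\pm d}$ with image of order $p$ exactly when it is $y^{\pm qd/p}$, $p$ divides $q$, and $\gcd(d,p)=1$.

The tuples $(\psi_i)$ of injective maps that satisfy (a)--(c) for some $d\neq0$ form a computable semilinear set. We show that each of them lies in $D(K,X)$, and in $D'(K,X)$ if $X\neq M$.

By (a)--(c), the map $k_0\mapsto h^d$ extends to the preimage of each factor in such a way that the factor embeds in $\bar\Gamma$. On a mark, use $g_i\psi_i(\cdot)g_i^{-1}$ with $g_i$ given by (a). For (b), note that an element inverting $h$ has infinite order in $\bar\Gamma$, since $\Gamma$ is torsion-free. The images of the factors are cyclic, so they are wandering on $\partial\mathbb H^2$. Apply Lemma~\ref{lem:pingpong}, taking for $G_0$ the image of the centralizer of $h$ and for $y_i$ the cusp $g_iP_{j(i)}$. The conjugated maps still agree on $K_0$, so they define a homomorphism on $K$. By the lemma it is a full embedding, and its datum is the given one. If $X\neq M$, a wandering open set contains infinitely many inequivalent interior cusps, so the embedding is non-filling.
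\end{proof}

\section{The Algorithm}\label{sec:main}

In this section, we prove Theorem~\ref{main}. We treat one-ended groups first and free products afterwards.

\subsection{One-Ended Groups}
Let $H=\pi_1(N)$ and $G=\pi_1(M)$ be one-ended, with $N$ and $M$ irreducible. Suppose that $G$ is not virtually solvable and $M$ is not Seifert fibered. We call a subgroup of $G$ \emph{non-filling} if it preserves a proper subtree of $\TT$ or, when $M$ is a single hyperbolic piece, if its limit set is smaller than that of $G$.

\begin{theorem}\label{thm:oneended}
If $G$ is not virtually solvable, one can decide whether $H$ embeds in $G$. If moreover $M$ is not Seifert fibered, one can decide whether $H$ embeds as a non-filling subgroup.
\end{theorem}

\begin{proof}
The group $\Z^2$ embeds unless $M$ is a single hyperbolic piece without boundary tori. When $M$ is not Seifert fibered, every copy of $\Z^2$ is non-filling, because it is parabolic or, by \eqref{acyl}, elliptic. So assume that $H\not\cong\Z^2$.

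Run through the splittings of Theorem~\ref{thm:list}, and through the assignments of pieces to their vertices in which only pared vertices receive hyperbolic pieces. By Lemma~\ref{lem:glue}, $H$ embeds exactly when, for one of these finitely many choices, the sets $D(K,X)$ contain matching data. For semilinear sets of data, matching is decidable by Lemma~\ref{lem:presburger}. At the Seifert vertices we use the sets computed in Theorem~\ref{thm:seifert}. We run two searches in parallel.

The first enumerates elements of $D(K,X)$ at the hyperbolic vertices, and answers yes when they extend to matching data. The second replaces these sets by the sets $D_n$ of Theorem~\ref{thm:hyp} for $n=1,2,\dots$, and answers no when none of the choices admits matching data. Both answers are correct, since $D_n\supseteq D(K,X)$. If $H$ embeds, the first search stops. If not, the second stops, since $D_n=D(K,X)$ at every hyperbolic vertex for large $n$.

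For non-filling subgroups, also choose one vertex and use $D'(K,X)$ there. This is justified by the last sentence of Lemma~\ref{lem:glue} when $\TT$ is not a point, and by the definitions when it is.
\end{proof}

\begin{lemma}\label{lem:solvable}
If $G$ is virtually solvable, one can decide whether $H$ embeds in $G$.
\end{lemma}

\begin{proof}
We may assume that $H$ is virtually solvable too. Each of the two groups is then $\Z^2$, the Klein bottle group, or the group of a closed flat, Nil or Sol manifold. Only eight of these groups are virtually abelian, so a finite table settles the case where $G$ is virtually abelian. Let $M$ be a Nil or Sol manifold, and let $L$ be the maximal nilpotent normal subgroup of $G$.

The group $\Z^2$ always embeds. Since $G$ is torsion-free, the Klein bottle group embeds exactly when $bab^{-1}=a^{-1}$ for some $a\neq1$ and some $b$. We claim that this happens exactly when $G/L$ has an involution. If $b$ maps to an involution, it has eigenvalue $-1$ on the rational Lie algebra of $L$, and a suitable eigenvector gives $a$. Conversely, given $a$ and $b$, a finite-index subgroup of $\langle a,b^2\rangle\cong\Z^2$ lies in $L$. No odd power of $b$ lies in $L$, since it inverts a nontrivial element of $L$. So $b$ has finite even order in $G/L$.

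If $N$ is closed, any embedding has finite index, so $N$ must have the same geometry as $M$.

Suppose that the geometry is Sol. Then $L\cong\Z^2$, and $G/L$ is infinite cyclic or infinite dihedral. Define $L_H\leq H$ in the same way. An embedding induces an embedding $H/L_H\to G/L$ that preserves the trace of the action on $\Z^2$. Only finitely many elements of infinite order in $G/L$ have a given trace. So there are finitely many such maps up to conjugacy, and we can list them. A lift is injective exactly when its determinant on $L_H$ is nonzero. Lemmas~\ref{lem:lift} and~\ref{lem:presburger} decide whether there is such a lift.

Suppose that the geometry is Nil. Let $\bar H$ and $\bar G$ be the plane crystallographic groups obtained by killing the fibers. Their orientation characters $w$ give the actions on the fibers. An embedding $H\to G$ induces an embedding $\bar\phi\from\bar H\to\bar G$ that preserves $w$. Conversely, any lift $H\to G$ of an embedding $\bar\phi$ is injective: its kernel lies in the fiber, and its image is not virtually abelian.

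By Lemma~\ref{lem:lift}, applied to the translation subgroup of $\bar G$, the homomorphisms $\bar\phi$ that preserve $w$ form finitely many families, each with a parameter $u\in\Z^k$. Injectivity is the nonvanishing of a determinant, which is a polynomial in $u$. The lifts of $\bar\phi$ correspond to the integer solutions $t$ of a system
\[
\delta t=q(u).
\]
Here $\delta$ is the coboundary matrix of a presentation of $H$ with coefficients in $\Z_w$, and $q$ is a computable integer-valued polynomial map, obtained by multiplying out in $L$.

The class of $q(u)$ in $\operatorname{coker}\delta$ is pulled back from $H^2(\bar H;\Z_w)$. This group has rank one. The class of the extension $H$ has infinite order in it and pulls back to zero. So the class of $q(u)$ is always torsion. Its vanishing therefore depends only on $q(u)$ modulo the order of the torsion subgroup of $\operatorname{coker}\delta$. This is a computable congruence condition on $u$, and Lemma~\ref{lem:presburger} applies.
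\end{proof}

\subsection{Free Products}
We need one observation. Suppose that a group acts on a tree without leaves and satisfies \eqref{acyl}. Then
\begin{equation}\label{wander}
\text{a subgroup preserving a proper subtree is wandering on the ends.}
\end{equation}
Indeed, take a path of five edges that meets the subtree only in its initial vertex, and let $U$ be the set of ends beyond it. If an element of the subgroup moves a point of $U$ into $U$, then it fixes the path, so it is trivial.

\begin{proof}[Proof of Theorem~\ref{main}]
By the prime decomposition and the loop theorem,
\[
H\cong H_1*\dots*H_k*F_r,\qquad G\cong G_1*\dots*G_l*F_t ,
\]
where $F_r$ and $F_t$ are free, and the other factors are nontrivial groups of irreducible manifolds with incompressible or empty boundary. Each of these factors is finite or one-ended, and we can tell which. We find the decompositions and the manifolds by enumerating such free products together with candidate isomorphisms. By Theorem~\ref{thm:oneended}, Lemma~\ref{lem:solvable}, and inspection of finite groups, we can decide whether a given $H_i$ embeds in a given $G_j$.

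If $G$ is finite, $\Z$ or $\Z/2*\Z/2$, it has finitely many isomorphism types of subgroups, and the answer can be read from the decomposition of $H$.

Suppose that $G$ has infinitely many ends. We claim that $H$ embeds exactly when each $H_i$ embeds in some $G_j$. Necessity is the Kurosh theorem. For sufficiency, write $G$ as a free product of two nontrivial groups and let it act on the ends of the Bass--Serre tree. The copies of the $H_i$ are wandering by \eqref{wander}, and so is the group generated by a hyperbolic element. Apply Lemma~\ref{lem:pingpong}.

Suppose that $G$ is one-ended, hence torsion-free. We may assume that every $H_i$ is one-ended. The trivial group and $\Z$ embed, and the case of one-ended $H$ is settled. So let $H$ be a nontrivial free product. If $G$ is virtually solvable, $H$ does not embed. If $M$ is Seifert fibered with hyperbolic base, a copy of $H$ meets the fiber trivially and so is a torsion-free discrete group of isometries of $\mathbb H^2$. In this case $H$ embeds exactly when it is free.

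In the remaining case we claim that $H$ embeds exactly when each $H_i$ embeds as a non-filling subgroup. This is decidable by Theorem~\ref{thm:oneended}, so the claim completes the proof.

Let $G$ act on the ends of $\TT$, or on its limit set if $\TT$ is a point. A non-filling subgroup is wandering. This follows from \eqref{wander} in the first case. In the second, the domain of discontinuity of the subgroup meets $\Lambda(G)$. So Lemma~\ref{lem:pingpong} gives sufficiency.

For necessity, let $H\leq G$ and suppose that some $H_i$ is not non-filling. If $\TT$ is a point, then $H$ has the same limit set as $G$. So $H$ has finite index or is a virtual fiber. As it contains a one-ended group, it is one-ended in both cases, which is a contradiction. Otherwise $H_i$ acts minimally on $\TT$, and so does $xH_ix^{-1}$ for any $x\in H\setminus H_i$. Both groups are one-ended, so both meet each edge stabilizer of $G$ nontrivially. Edge stabilizers are abelian. But in the free product $H$, no nontrivial element of $H_i$ commutes with a nontrivial element of $xH_ix^{-1}$. This contradiction proves the claim.
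\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
The group $\pi_1(S)$ is the group of an orientable $I$-bundle over $S$, and every homomorphism $\pi_1(S)\to\pi_1(M)$ is induced by a map. So Theorem~\ref{main} gives the first statement. If $M$ is hyperbolic of finite volume, it has a surface subgroup of some genus $g\geq2$~\cite{CLR97,KM12}. We test $g=2,3,\dots$ in turn.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
A cover of $M$ whose group is isomorphic to $\pi_1(N)$ is homotopy equivalent to $N$. It is therefore closed, and so homeomorphic to $N$~\cite[\S2.1]{AFW15a}. Thus $N$ covers $M$ exactly when $\pi_1(N)$ embeds in $\pi_1(M)$.
\end{proof}

\end{document}
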